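\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\Ha{\mathcal H}
\def\Om{\Omega}
\def\e{\varepsilon}
\def\E{\mathcal E}
\def\n{\mathbf n}
\def\z{\mathbf z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\title{Regular and Singular Interfaces in an Optimal Design Problem\\ with a Volume Constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider mixtures of two materials with convex bulk energies of $p$-growth, a perimeter penalization and a volume constraint. The two energies are not assumed to be close. The interface is shown to be regular outside a closed set of dimension less than $n-1$. In the plane, for quadratic energies, the singular set is empty, which proves a conjecture of Larsen. On the other hand, we construct minimizers with a singular set of dimension $n-4$, for which the H\"older exponent $1/p'$ cannot be improved.
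\end{abstract}

\section{Introduction and statements}

Let $\Om\subset\R^n$, $n\ge2$, be bounded, open and connected. When one material fills a set of finite perimeter $E\subset\Om$ and another fills its complement, the energy of a state $u\in W^{1,p}(\Om)$, $p>1$, is
\begin{equation}\label{energy}
\mathcal I(u,E):=\int_\Om\bigl(F(\nabla u)+\chi_EG(\nabla u)\bigr)\,dx+P(E,\Om).
\end{equation}
Our hypotheses are those of Carozza, Fonseca and Passarelli di Napoli \cite{CFP}. Each integrand $H\in\{F,G\}$ is of class $C^1$ and, for some $\mu\ge0$ and $\ell_H,L_H>0$,
\begin{gather}
0\le H(\xi)\le L_H(\mu^2+|\xi|^2)^{\frac p2},\tag{H1}\\
\int_\Om H(\xi+\nabla\varphi)\,dx\ge\int_\Om\Bigl(H(\xi)+\ell_H(\mu^2+|\xi|^2+|\nabla\varphi|^2)^{\frac{p-2}2}|\nabla\varphi|^2\Bigr)dx\tag{H2}
\end{gather}
whenever $\xi\in\R^n$ and $\varphi\in C^1_0(\Om)$. Given $u_0\in W^{1,p}(\Om)$ and $0<d<|\Om|$, the problem is
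\begin{equation}
\min\{\mathcal I(u,E):\ u=u_0\text{ on }\partial\Om,\ |E|=d\}.\tag{P}
\end{equation}
We normalize $E$ so that $\partial E\cap\Om$ is the support of $D\chi_E$ in $\Om$. The \emph{singular set} $\Sigma$ consists of the points of $\partial E\cap\Om$ near which $\partial E$ is not a $C^1$ hypersurface. It is closed in $\Om$.

The first theorem needs no further assumption.

\begin{Thm}\label{T1}
Let $F,G$ satisfy {\rm(H1)--(H2)} and let $(u,E)$ solve {\rm(P)}. Then $u\in C^{0,1/p'}_{\rm loc}(\Om)$, where $p'=p/(p-1)$, and
$$\Ha^{n-1-\e}(\Sigma)=0$$
for some $\e>0$ depending only on $n,p,\ell_F,L_F,\ell_G,L_G$. In $\Om\setminus\Sigma$, for every $\eta<1$, $u$ is locally $C^{0,\eta}$ and $\partial E$ is a $C^{1,\eta/2}$ hypersurface.
\end{Thm}

In \cite[Theorem 1.1]{CFP} the H\"older continuity and $\Ha^{n-1}((\partial E\setminus\partial^*E)\cap\Om)=0$ are obtained for $p$-homogeneous $F$; see \cite{Lam} for lower order terms. The regularity of the interface in \cite[Theorem 1.3]{CFP} holds in a set of full Lebesgue measure, which a priori may miss the interface. For the model functional
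\begin{equation}\label{model}
\int_\Om(a\chi_E+b\chi_{\Om\setminus E})|\nabla u|^2\,dx+P(E,\Om),\qquad a>b>0,
\end{equation}
studied by Ambrosio and Buttazzo \cite{AB} and by Lin \cite{Lin}, the bound $\dim\Sigma<n-1$ is due to De Philippis and Figalli \cite{DF} and to Fusco and Julin \cite{FJ}. More general quadratic energies are treated in \cite{LK,EL}.

Much more is true for similar materials. By \cite[Theorem 1.2]{CFP}, which extends \cite{EF}, a smallness condition on $L_G/(\ell_F+\ell_G)$ gives
\begin{equation}\label{full}
u\in C^{0,\frac1{p'}+\delta}_{\rm loc}(\Om)\ \text{ for some }\delta>0,\qquad \dim\Sigma\le n-8,
\end{equation}
with $\Sigma=\emptyset$ if $n\le7$. The natural question is whether this condition is needed. For \eqref{model} in the plane, Larsen \cite{La1,La2} proved the regularity of each component and conjectured that $\Sigma=\emptyset$, the difficulty being that components might accumulate. Lamberti and Lemenant \cite{LL} confirmed this for $a<4b$. We prove it for all $a,b$, and for a wider class of energies.

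\begin{Thm}\label{T2}
Let $n=p=2$, let $F,G$ satisfy {\rm(H1)--(H2)}, and assume that
$$(F+G)(\xi)=Q(\xi)+o(|\xi|^2)\qquad\text{as }|\xi|\to\infty$$
for a quadratic form $Q$. Then $\Sigma=\emptyset$ for every solution $(u,E)$ of {\rm(P)}. Hence $u\in C^{0,\eta}_{\rm loc}(\Om)$ and $\partial E\cap\Om$ is a locally finite union of disjoint $C^{1,\eta/2}$ curves, for every $\eta<1$.
\end{Thm}

In the full class of \cite{CFP}, however, both assertions in \eqref{full} are false without the smallness condition.

\begin{Thm}\label{T3}
There is $p_0>1$ with the following property. Assume that either
$$\text{\rm(i)}\quad k=2,\ \ 1<p<p_0,\qquad\text{or}\qquad\text{\rm(ii)}\quad k=4,\ \ 1<p<\infty,$$
and let $n\ge2k$. Then there exist $p$-homogeneous $F,G$ satisfying {\rm(H1)--(H2)}, a Lipschitz domain $\Om\subset\R^n$, data $u_0,d$ and a solution $(u,E)$ of {\rm(P)} such that
$$\Sigma=\{0\}\times(0,1)^{n-2k}\qquad\text{and}\qquad u\notin C^{0,\eta}_{\rm loc}(\Om)\ \text{ for every }\eta>1/p'.$$
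In case {\rm(ii)} with $p=2$, $F$ and $G$ are quadratic forms.
\end{Thm}

Thus singular interfaces occur in $\R^4$, and the exponent $1/p'$ in Theorem \ref{T1} is optimal for every $p$ when $n\ge8$. We do not know whether singularities occur for $n=3$, or for $n=2$ outside the setting of Theorem \ref{T2}. The optimal bound for $\dim\Sigma$ also remains open. Our examples are anisotropic, so they do not decide \eqref{full} for the functional \eqref{model} when $n\ge3$.

The proof of Theorem \ref{T1} follows the scheme of \cite{FJ}. The new point is a decay estimate across a flat interface which needs no upper bound on the second derivatives of $F$ and $G$.

For Theorem \ref{T2} we first show that the components of $\R^2\setminus E$ in a blow-up are convex, in the spirit of \cite{La2}. Bounded components are then excluded by moving an isolated compact piece. This idea, and the topological step that produces the piece, come from the recent solution of the Mumford--Shah conjecture by Deangelis \cite{De}; see also \cite{OA}. Here the piece carries bulk energy. We move it together with its polarization, in the sense of the Hashin--Shtrikman principle (see \cite{TW}). The resulting energy bound is harmonic in the displacement, as in Earnshaw's theorem.

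Theorem \ref{T3} is proved by a calibration of the type introduced in \cite{ABD}. The material in $E$ is taken very stiff, so that the problem is close to an anisotropic one-phase version of that of \cite{ACKS}. Homogeneous two-phase solutions of degree less than one for two different operators appear in \cite{CDS}. Case (i) exploits Morgan's discovery \cite{Mo} that the cone over the Clifford torus minimizes an anisotropic perimeter, and its proof by foliation in \cite{MY}. Case (ii) uses a variant of the subcalibration of Simons' cone in \cite{DP}.

Section 2 contains the preliminaries. Theorems \ref{T1} and \ref{T2} are proved in Sections 3 and 4. Section 5 gives a minimality criterion for cones, from which Theorem \ref{T3} is deduced in Section 6.

\section{Notations and Preliminary Results}

The letters $c,C$ denote positive constants that may change from line to line. We put
$$\gamma:=1/p',\qquad\langle\xi\rangle:=(\mu^2+|\xi|^2)^{1/2},$$
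and write $H^*$ for the convex conjugate of $H$. Condition (H2) implies that $H-c(p)\ell_H\langle\cdot\rangle^p$ is convex (see \cite[Section 2]{CFP}). So, for suitable $\ell,L>0$, both $F$ and $G$ belong to
$$\mathcal K_\mu:=\{H:\ 0\le H\le L\langle\cdot\rangle^p,\ \ H-\ell\langle\cdot\rangle^p\text{ is convex}\}.$$
Differentiability is not required in $\mathcal K_\mu$, because it may be lost in a blow-up. For $H\in\mathcal K_\mu$ and $\sigma\in\partial H(\xi)$, convexity gives
\begin{equation}\label{struct}
\min\{H(\xi),\sigma\cdot\xi\}\ge c|\xi|^p-C\mu^p,\qquad|\sigma|\le C\langle\xi\rangle^{p-1}.
\end{equation}

Let $F,G\in\mathcal K_\mu$ and $W(x,\xi):=F(\xi)+\chi_E(x)G(\xi)$. We call $u$ an \emph{equilibrium} for $E$ if it is a local minimizer of $\int W(x,\nabla u)$. We call $(u,E)$ a \emph{$\Lambda$-minimizer} if $\mu^p\le\Lambda$ and passing to any pair $(v,E')$, which differs from $(u,E)$ in a compact subset of a ball of the domain, lowers the energy by at most $\Lambda|E\triangle E'|$. In that case
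\begin{equation}\label{scale}
\bigl(r^{-\gamma}u(x+r\,\cdot),\ (E-x)/r\bigr)
\end{equation}
is a $\Lambda r$-minimizer for the integrands $rF(r^{-1/p}\cdot)$, $rG(r^{-1/p}\cdot)\in\mathcal K_{r^{1/p}\mu}$.

We use the theory of perimeter minimizers as in \cite{Ma}, and the following known results.

\begin{Thm}\label{known}
{\rm(a) \cite[Theorem 1.4]{CFP}} Every solution of {\rm(P)} is a $\Lambda$-minimizer for some $\Lambda$.

{\rm(b) \cite[Theorem 2.2]{FF}} If $F\in\mathcal K_\mu$ and $v$ is a local minimizer of $\int F(\nabla v)$ in $B_r$, then $\sup_{B_{r/2}}\langle\nabla v\rangle^p\le Cr^{-n}\int_{B_r}\langle\nabla v\rangle^p$.

{\rm(c) \cite[Chapters 6, 7]{Gi}} There is $q=q(n,p,\ell,L)\in(1,2)$ such that equilibria belong to $L^\infty_{\rm loc}\cap W^{1,pq}_{\rm loc}$, with local bounds in terms of $\mu$ and $\|u\|_{W^{1,p}}$. Only the growth and coercivity of $W$ are needed.

{\rm(d) \cite{Ta}} Let $0<\alpha<1/2$. Assume that $P(E,B_r(x))\le P(E',B_r(x))+Cr^{n-1+2\alpha}$ for all small balls in an open set and all $E'$ with $E\triangle E'\Subset B_r(x)$. Then the blow-ups of $E$ at boundary points are minimizing cones, and $\partial E$ is a $C^{1,\alpha}$ hypersurface near each point where one of them is a half-space.
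\end{Thm}

\begin{Lem}\label{comp}
Let $F_h,G_h\in\mathcal K_{\mu_h}$ with $\mu_h\to\mu$, let $\chi_{E_h}\to\chi_E$ in $L^1(B_1)$, and let $u_h$ be equilibria for $E_h$, bounded in $W^{1,p}(B_1)$. Along a subsequence, $F_h\to F$ and $G_h\to G$ locally uniformly, with $F,G\in\mathcal K_\mu$, and $u_h$ converges strongly in $W^{1,p}_{\rm loc}(B_1)$ to an equilibrium $u$ for $E$. If $(u_h,E_h)$ are $\Lambda_h$-minimizers and $\Lambda_h\to0$, then $(u,E)$ is a $0$-minimizer.
\end{Lem}

\begin{proof}
By \eqref{struct} we may assume that the integrands converge and that $u_h\rightharpoonup u$. By Theorem \ref{known}(c), $|\nabla u_h|^p$ is locally equi-integrable, so $W_h(x,\nabla u_h)-W(x,\nabla u_h)\to0$ in $L^1_{\rm loc}$. Let $\eta$ be a cut-off function. Comparing $u_h$ with $u_h+\eta(u-u_h)$ and using convexity, we get
$$\limsup_h\int\eta W(x,\nabla u_h)\le\int\eta W(x,\nabla u).$$
Since $W-\ell\langle\cdot\rangle^p$ is convex, lower semicontinuity yields $\int\eta\langle\nabla u_h\rangle^p\to\int\eta\langle\nabla u\rangle^p$, and hence strong convergence. Minimality passes to the limit by testing with $u_h+\varphi$. For the last assertion one also replaces $E_h$ by $(E'\cap B)\cup(E_h\setminus B)$, where the ball $B$ is chosen so that the traces of $\chi_{E_h}$ converge in $L^1(\partial B)$ and no perimeter measure charges $\partial B$.
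\end{proof}

\begin{Lem}\label{flat}
Let $\mu\le1$ and let $u$ be an equilibrium in $B_1$ for an arbitrary half-space, with $\int_{B_1}|\nabla u|^p\le1$. Then $\int_{B_r}|\nabla u|^p\le C_\delta r^{n-\delta}$ for all $r,\delta\in(0,1)$, where $C_\delta=C(n,p,\ell,L,\delta)$.
\end{Lem}

\begin{proof}
Assume that $E=\{x_n>t_0\}$ and that $u$ has mean zero. Let $\nabla'$ be the gradient in $x'=(x_1,\dots,x_{n-1})$.

\smallskip\noindent{\bf Step 1.} {\it $\nabla'u$ is bounded in $L^m(B_{1/2})$ for every $m<\infty$.}
Mollify $\chi_E$ in $x_n$, and replace $H=F,G$ by $\int H\bigl(\xi+h^{-1}(1+|\xi|^2)^{1/2}\zeta\bigr)\varrho(\zeta)\,d\zeta$, where $\varrho$ is a radial mollifier. The new integrands satisfy \eqref{struct} and $D^2H\ge c\langle\xi\rangle^{p-2}$ uniformly, with $\mu^2+h^{-2}$ in place of $\mu^2$. They also satisfy $|D^2H|\le C_h\langle\xi\rangle^{p-2}$. The minimizers with boundary datum $u$ are therefore smooth, and they converge weakly to $u$ by strict convexity. So it suffices to prove an a priori estimate.

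Let $\sigma=D_\xi W(x_n,\nabla u)$, let $w=\partial_iu$ with $i<n$, let $j\ge0$ be an integer and $\eta$ a cut-off function. Put $I_j=\int_{{\rm spt}\,\eta}\langle\nabla u\rangle^pw^{2j}$. Test $\dv\partial_i\sigma=0$ with $\eta^2w^{2j+1}$ and integrate by parts the term containing $\nabla\eta$:
$$c\int\eta^2w^{2j}\langle\nabla u\rangle^{p-2}|\nabla w|^2\le\int\sigma\cdot\partial_i(w^{2j+1}\nabla\eta^2)\le C\int\eta w^{2j}\langle\nabla u\rangle^{p-1}|\nabla w|+CI_j.$$
By Young's inequality the left side is at most $CI_j$. Now test $\dv\sigma=0$ with $\eta^2uw^{2j+2}$. As $u$ is locally bounded and $|w|\le\langle\nabla u\rangle$,
$$\int\eta^2\langle\nabla u\rangle^pw^{2j+2}\le C+C\int\eta^2\langle\nabla u\rangle^{p-1}|w|^{2j+1}|\nabla w|+C\int\eta\langle\nabla u\rangle^p|w|^{2j+1}.$$
Young's inequality and the previous bound show that the left side is at most $C(1+I_j)$. The claim follows by induction on $j$.

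\smallskip\noindent{\bf Step 2.} {\it Conclusion.}
Let $e(r)$ and $e_0(r)$ be the means over $B_r$ of $|\nabla u|^p$ and of $1+|\nabla'u|^p$. By Step 1, $e_0(r)\le C_\delta r^{-\delta}$. We claim that there is $C_0$ such that, for each $\tau<1/2$,
\begin{equation}\label{it}
e(\tau r)\le C_0e(r)+C_\tau e_0(r).
\end{equation}
Choosing $\tau$ with $C_0\le\tau^{-\delta/2}$ and iterating then proves the lemma.

If \eqref{it} fails for every $C_\tau$, there is a sequence of counterexamples with $e_0(r)/e(r)\to0$. Rescale them to $B_1$ so that $e(1)=1$. Lemma \ref{comp} gives a limit equilibrium $v=v(x_n)$, with $\mu=0$, for which $e(1)\le1$ and $e(\tau)\ge C_0$. By convex duality there is a divergence-free field $\sigma\in\partial_\xi W(x,\nabla v)$. By \eqref{struct},
$$|\sigma|\le C|v'|^{p-1}\le C\sigma_n\,{\rm sgn}\,v'.$$
Fix a cut-off function $\eta(x')$ supported in $\{|x'|<1/2\}$ and put $m(t)=\int\sigma_n(x',t)\eta(x')\,dx'$. For $|t|<1/2$, $|m|$ is comparable to $|v'|^{p-1}$, and $\dv\sigma=0$ gives $|m'|\le C|m|$. Gronwall's lemma bounds $|v'|$ on $(-1/2,1/2)$ independently of $\tau$. This is a contradiction if $C_0$ is large.
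\end{proof}

\section{Proof of Theorem \ref{T1} -- Partial regularity}

We prove the theorem for every $\Lambda$-minimizer. Set
$$\omega(x,r):=r^{1-n}\int_{B_r(x)}|\nabla u|^p+\Lambda r,\qquad\beta(x,r):=\inf_Hr^{-n}|(E\triangle H)\cap B_r(x)|,$$
where $H$ ranges over all half-spaces, including those which contain or miss the ball. Both quantities are invariant under \eqref{scale}.

\begin{proof}[Proof of Theorem \ref{T1}]
{\bf Step 1.} {\it Energy bound.} Let $B_r=B_r(x)\Subset\Om$ with $\Lambda r\le1$. Comparison with $(u,E\setminus B_r)$ gives
\begin{equation}\label{upper}
\int_{E\cap B_r}\langle\nabla u\rangle^p+P(E,B_r)\le Cr^{n-1}.
\end{equation}
Let $v$ minimize $\int_{B_r}F(\nabla v)$ with $v=u$ on $\partial B_r$, so that $\int_{B_r}\langle\nabla v\rangle^p\le C\int_{B_r}\langle\nabla u\rangle^p$. Compare $v$ with $(u+v)/2$, and $u$ with $u+t(v-u)$ as $t\to0^+$. For every $\epsilon>0$ we get
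\begin{align*}
c\int_{B_r}(\langle\nabla u\rangle+\langle\nabla v\rangle)^{p-2}|\nabla u-\nabla v|^2&\le\int_{B_r}\bigl(F(\nabla u)-F(\nabla v)\bigr)\\
&\le C\int_{E\cap B_r}\langle\nabla u\rangle^{p-1}|\nabla u-\nabla v|\le\epsilon\int_{B_r}|\nabla u|^p+C_\epsilon r^{n-1}.
\end{align*}
With Theorem \ref{known}(b), this yields
$$\int_{B_{\tau r}}|\nabla u|^p\le C(\tau^n+\epsilon)\int_{B_r}|\nabla u|^p+C_\epsilon r^{n-1}\qquad(0<\tau<1).$$
For suitable $\tau$ and $\epsilon$ we obtain $\omega(x,\tau r)\le\frac12\omega(x,r)+C$. So $\omega$ is locally bounded, and $u\in C^{0,\gamma}_{\rm loc}$ by Morrey's lemma.

\smallskip\noindent{\bf Step 2.} {\it Two decay estimates.} Let $\delta\in(0,1)$. For every small $\tau$ there is $\epsilon_1>0$ such that
\begin{equation}\label{dec1}
\beta(x,r)\le\epsilon_1\quad\Longrightarrow\quad\omega(x,\tau r)\le\tau^{1-\delta}\omega(x,r).
\end{equation}
Otherwise take counterexamples with $\beta\to0$, rescale them to $B_1$, and divide $u$ by $\omega(0,1)^{1/p}$. This gives equilibria with $\mu\le1$. Lemmas \ref{comp} and \ref{flat} then lead to $\tau^{1-\delta}\le C_{\delta/2}\tau^{1-\delta/2}+\tau$, which is false for small $\tau$.

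Next, suppose that $E$ minimizes the perimeter in $B_1$ and that $\beta(0,1)$ is small. By De Giorgi's theorem and the interior estimates for minimal graphs, $\partial E\cap B_{1/4}$ is smooth or empty, and $\beta(0,\tau)\le C(n)\tau\beta(0,1)$. By Lemma \ref{comp} and \eqref{upper}, limits of $\Lambda$-minimizers with $\omega(0,1)\to0$ minimize the perimeter. Hence, if $\tau$ and $\epsilon_1$ are small, there is $\epsilon_2>0$ such that
\begin{equation}\label{dec2}
\beta(x,r)\le\epsilon_1,\quad\omega(x,r)\le\epsilon_2\quad\Longrightarrow\quad\beta(x,\tau r)\le\epsilon_1.
\end{equation}

\smallskip\noindent{\bf Step 3.} {\it Regularity criterion.} There is $\epsilon_0>0$ such that
\begin{equation}\label{crit}
\beta(x,r)+\omega(x,r)<\epsilon_0\quad\Longrightarrow\quad\Sigma\cap B_{r/2}(x)=\emptyset.
\end{equation}
Indeed, we can iterate \eqref{dec1} and \eqref{dec2}, with $\delta=1/2$, at every $y\in B_{r/2}(x)$. This gives $\omega(y,t)\le C(t/r)^{1/2}$ for $t\le r/2$, and $\beta(y,\tau^jr/2)\le\epsilon_1$ for all $j$. Comparison with $(u,E')$ shows that
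$$P(E,B_t(y))\le P(E',B_t(y))+Ct^{n-1}\omega(y,t)\qquad\text{if }E\triangle E'\Subset B_t(y).$$
So Theorem \ref{known}(d) applies. At each $y\in\partial E\cap B_{r/2}(x)$ some blow-up is a minimizing cone with $\beta(0,1)\le\epsilon_1$, hence a half-space. This proves \eqref{crit}.

Conversely, $\beta(y,t)\to0$ as $t\to0$, locally uniformly in $\Om\setminus\Sigma$. By \eqref{dec1}, locally there $\omega(y,t)\le C_\delta t^{1-\delta}$ for every $\delta>0$. Morrey's lemma and Theorem \ref{known}(d) give the stated regularity in $\Om\setminus\Sigma$. It also follows that the hypothesis of \eqref{crit} holds at every $x\notin\Sigma$ for small $r$. Consequently, \emph{when minimizers converge as in Lemma \ref{comp}, limits of singular points are singular.}

\smallskip\noindent{\bf Step 4.} {\it Size of $\Sigma$.} Let $q$ be as in Theorem \ref{known}(c). If $\limsup_{r\to0}\omega(x,r)>0$, H\"older's inequality gives $\limsup_{r\to0}r^{q-n}\int_{B_r(x)}|\nabla u|^{pq}>0$. Such points form an $\Ha^{n-q}$-null set. So if $\Ha^{n-q}(\Sigma)>0$, the density theorem for Hausdorff content provides $x\in\Sigma$ and $r_h\to0$ with
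$$\lim_{r\to0}\omega(x,r)=0,\qquad\Ha^{n-q}_\infty(\Sigma\cap B_{r_h}(x))\ge cr_h^{n-q}.$$
A subsequence of the rescalings \eqref{scale} converges to a perimeter minimizer. By Step 3 and the upper semicontinuity of $\Ha^{n-q}_\infty$ on compact sets, its singular set has positive $\Ha^{n-q}$ measure. This contradicts Federer's bound $n-8$. The theorem follows with $\e=q-1$.
\end{proof}

\section{Proof of Theorem \ref{T2} -- Full regularity in the plane}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that $\Sigma\neq\emptyset$ and blow up at a singular point. By Lemma \ref{comp} and Section 3 we obtain a $0$-minimizer in $\R^2$, again called $(u,E)$, with
\begin{equation}\label{entire}
F,G\in\mathcal K_0,\quad F+G=Q,\quad0\in\Sigma,\quad\int_{B_R}|\nabla u|^2+P(E,B_R)\le CR\ \text{ for all }R>0.
\end{equation}
Write $Q(\xi)=\frac12M\xi\cdot\xi$ with $M$ symmetric and positive definite, and $\mathcal L=\dv(M\nabla\,\cdot)$. Since $F$ and $G$ are convex with smooth sum, they are $C^1$. By Section 3, $\Ha^1(\Sigma)=0$, so $\partial E$ has locally finite length. We may thus take $E$ open, and then $K:=\R^2\setminus E$ is the closure of its interior.

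\smallskip\noindent{\bf Step 1.} {\it If $H$ is an open half-plane, $E\cap H$ has no bounded component.}
Let $D$ be such a component. It has finite perimeter because $\partial D\subset\partial E\cup\partial H$. Near each point of $(\partial D\cap H)\setminus\Sigma$ the sets $D$ and $E$ coincide. Removing $D$ from $E$ therefore changes the perimeter by at most
$$\Ha^1(\partial^*D\cap\partial H)-\Ha^1(\partial^*D\cap H).$$
This is negative, since $\int_{\partial^*D}\nu_D=0$ and the normal of a bounded set cannot be almost everywhere parallel to one line. The bulk energy does not increase, as $G\ge0$. This contradicts minimality.

\smallskip\noindent{\bf Step 2.} {\it $K$ contains the convex hull of each compact connected set $S\subset K$.}
Let $V$ be the interior of the hull. If $V=\emptyset$, then $S$ is a segment or a point. Otherwise suppose that $x\in V\cap E$, and let $D$ be the component of $V\setminus S$ containing $x$.

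The components of $\partial V\setminus S$ are open segments with endpoints in $S$, and $\overline D$ meets at most one of them. Indeed, an arc in $D$ joining two of them would cut $\overline V$ into two parts, both meeting $S$. So there is an open half-plane $H\supset V$ with $\partial D\subset S\cup\partial H$. The component of $E\cap H$ containing $x$ then lies in $D$, contrary to Step 1.

In particular, each component of the interior of $K$ is convex.

\smallskip\noindent{\bf Step 3.} {\it Each component $O$ of the interior of $K$ is unbounded.}
Suppose that $\overline O\subset B_R$. The component of $K\cap\overline B_R$ containing $\overline O$ is convex by Step 2, so it equals $\overline O$. A component of a compact space is the intersection of its open and closed neighbourhoods. Hence there is a compact set $K'$, relatively open in $K$, with $\overline O\subset K'\subset B_R$. Let $D$ be the component of the open set $\R^2\setminus(K\setminus K')$ containing $\overline O$, and put
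$$K_0:=K\cap D,\qquad K_1:=K\setminus D,\qquad\Pi_i:=\chi_{K_i}DG(\nabla u).$$
Then $K_0$ is compact and $K_1$ is closed.

The bulk density is $Q-\chi_KG$, so $\mathcal Lu=\dv(\Pi_0+\Pi_1)$. Let $w_0$ be the convolution of $\dv\Pi_0$ with the fundamental solution of $\mathcal L$, and let $w_1=u-w_0$. Then $\nabla w_0\in L^2(\R^2)$, and $w_0=O(|x|^{-1})$, $\nabla w_0=O(|x|^{-2})$ at infinity. The field $\sigma:=M\nabla w_1-\Pi_1$ is divergence-free, and $\mathcal Lw_1=0$ in $D$.

For $(t,\lambda)\in\R^2\times\R$ near $(0,1)$ define
$$\widetilde K_0=\lambda K_0+t,\qquad\widetilde w_0(\lambda x+t)=\lambda w_0(x),\qquad\widetilde\Pi_0(\lambda x+t)=\Pi_0(x).$$
We compare $(u,K)$ with $v=w_1+\widetilde w_0$ and $\widetilde K=\widetilde K_0\cup K_1$. By \eqref{entire},
$$R^{-2}\int_{B_{2R}\setminus B_R}(|\nabla u|+|\sigma|)\le CR^{-1/2}\qquad\text{for large }R.$$
So the difference of the energies is an absolutely convergent integral. Cutting off at radius $R\to\infty$ shows that it is nonnegative, and also that $\int\sigma\cdot\nabla\widetilde w_0=0$.

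Put $\widetilde\Pi=\widetilde\Pi_0+\Pi_1$ and $e_i=Q(\nabla w_i)-\Pi_i\cdot\nabla w_i+G^*(\Pi_i)$, and define $\widetilde e_0$ likewise. Since $G^*(0)=0$,
$$Q(\nabla v)-\chi_{\widetilde K}G(\nabla v)=e_1+\widetilde e_0+\sigma\cdot\nabla\widetilde w_0-\widetilde\Pi_0\cdot\nabla w_1-\mathcal R_{t,\lambda},$$
where
$$\mathcal R_{t,\lambda}:=\chi_{\widetilde K}\bigl(G(\nabla v)+G^*(\widetilde\Pi)-\widetilde\Pi\cdot\nabla v\bigr)\ge0,\qquad\mathcal R_{0,1}=0.$$
Minimality now reads
\begin{equation}\label{earn}
0\le\int\mathcal R_{t,\lambda}\le\Psi(t,\lambda)-\Psi(0,1),
\end{equation}
with
$$\Psi(t,\lambda):=\lambda P(K_0)+\lambda^2\Bigl(\int e_0-\int_{K_0}\Pi_0(x)\cdot\nabla w_1(\lambda x+t)\,dx\Bigr).$$
The function $t\mapsto\Psi(t,1)$ is $\mathcal L$-harmonic and has a local minimum at $0$. It is therefore constant, and \eqref{earn} gives $\mathcal R_{t,1}=0$. This means that
$$DG\bigl(\nabla w_0(x)+\nabla w_1(x+t)\bigr)=DG\bigl(\nabla w_0(x)+\nabla w_1(x)\bigr)\qquad\text{for a.e. }x\in K_0.$$
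As $G$ is strictly convex, $\nabla w_1$ is constant in $O$, and by analyticity in $D$. Thus $\Psi(0,\lambda)=P(K_0)\lambda+b\lambda^2$ for some $b\in\R$. Criticality at $\lambda=1$ forces $b=-P(K_0)/2<0$. So $\lambda=1$ is a strict maximum, contrary to \eqref{earn}.

\smallskip\noindent{\bf Step 4.} {\it Conclusion.}
A component $O$ which meets $B_1$ is convex, unbounded and omits the origin, so $\Ha^1(\partial O\cap B_2)\ge1$. A point of $\partial E\setminus\Sigma$ lies on the boundary of only one component. Hence finitely many components meet $B_1$. Blowing up once more at the origin, we obtain a $0$-minimizer satisfying \eqref{entire} for which $E$ is a finite union of sectors.

Fix one of these sectors and a closed segment $I\not\ni0$ on one of its sides. Let $S_t$ be the rectangle of base $I$ and small height $t$ inside the sector. Pushing the side inwards, we can remove $S_t$ from $E$ at a cost in perimeter of at most $Ct^2$. Hence $\int_{S_t}G(\nabla u)\le Ct^2$, and $t^{-1}\int_{S_t}|\nabla u|\to0$. It follows that, across $I$, the field $\chi_E\nabla u$ is curl-free and $M\chi_E\nabla u$ is divergence-free. So this field is analytic near the midpoint of $I$ and vanishes on one side. Therefore $\nabla u=0$ in the sector, and thus in all of $E$.

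Since $DG(0)=0$, we get $\dv DF(\nabla u)=0$ in $\R^2$. Theorem \ref{known}(b) and \eqref{entire} give $\sup_{B_{R/2}}|\nabla u|^2\le C/R$, so $u$ is constant. Then $E$ minimizes the perimeter in $\R^2$ and has no singular point. This contradicts \eqref{entire}.
\end{proof}

\section{A Minimality Criterion for Cones}

Let $k\ge2$. For $X=(x,y)\in\R^k\times\R^k$ we write
$$r=|x|,\quad s=|y|,\quad R=|X|,\quad\tau=r/s,\quad e_r=(x/r,0),\quad e_s=(0,y/s),$$
and a dot stands for $\tau\,d/d\tau$. Homogeneous functions are required to be regular only away from the origin.

Let $\E$ be an odd analytic function on $\R$ with $\E'>0$ and $\E(1/a)=1/\E(a)$. Define
\begin{equation}\label{norm}
\|\xi\|:=|\xi_y|\,\varphi(|\xi_x|/|\xi_y|),\qquad\frac{\varphi'(a)}{\varphi(a)}=\frac{\E(a)}{1+a\E(a)},\qquad\varphi(0)=1.
\end{equation}
Then $\varphi$ is even, $\varphi(a)=a\varphi(1/a)$ for $a>0$, $\varphi-a\varphi'>0$, and $\varphi''=\varphi\E'/(1+a\E)^2>0$. So \eqref{norm} is a norm, symmetric in $\xi_x,\xi_y$, whose square is smooth with positive definite Hessian away from $0$. The choice $\E(a)=a$ gives the Euclidean norm. We denote the gradient of the norm by $\mathcal N$ and the dual norm by $\|\cdot\|_*$. For $F=\frac1p\|\cdot\|^p$ we have $F^*=\gamma\|\cdot\|_*^{1/\gamma}$.

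For an unknown function $a(\tau)$ put
$$m=\tau a,\qquad q=\frac{\E(a)}\tau,\qquad e=\frac{a\E'(a)}{\E(a)},\qquad q_*=1-\frac\gamma{k-1},$$
and consider the equation
\begin{equation}\label{ode}
\bigl[(p-1)m(1+q)^2+eq(1-m)^2\bigr]\frac{\dot a}a=(1+mq)\bigl[(k-1)(1-m)(q_*-q)-\gamma m(1+q)\bigr].
\end{equation}

\begin{Lem}\label{cone}
For $p\ge1$, \eqref{ode} has a unique odd analytic solution near $\tau=0$ with $a'(0)>0$, and this solution depends analytically on $p$. For $p=1$ and $m<1$, \eqref{ode} means that $\dv\mathcal N(e_s-ae_r)=0$. For $p>1$, $m$ increases and reaches $1$ at a finite $\tau_0$. The function
$$U=s^\gamma g(\tau),\qquad g(\tau)=\exp\Bigl(-\gamma\int_0^\tau\frac a{1-m}\Bigr),$$
is then smooth in $\{\tau\le\tau_0\}$, vanishes for $\tau=\tau_0$, and satisfies $\nabla U\ne0$ and $\dv DF(\nabla U)=0$.
\end{Lem}

\begin{proof}
With $a=\tau\hat a(T)$ and $T=\tau^2$, \eqref{ode} takes the form
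$$2T\hat a'=\frac{k-1-\gamma}{\E'(0)}-k\hat a+T\,\Theta(T,\hat a,p),$$
where $\Theta$ is analytic for $\hat a>0$ and $T$ small. The first assertion is thus the classical theorem of Briot and Bouquet.

Let $p>1$. We have $q(0)=(k-1-\gamma)/k<q_*$, and $\dot q=q(e\dot a/a-1)<0$ whenever $q=q_*$. So $q<q_*$ throughout. Equation \eqref{ode} can be rewritten as
\begin{equation}\label{lam}
\dot m=\gamma m+(1-m)\lambda,\qquad\lambda:=m\,\frac{\gamma mq(1+q)+eq(1-m)/p+(k-1)(1+mq)(q_*-q)}{(p-1)m(1+q)^2+eq(1-m)^2}.
\end{equation}
Hence $\dot m\ge\gamma m$ while $m\le1$, and the solution continues until $m=1$. There \eqref{ode} is regular and $\dot m=\gamma$, so $g$ is smooth with a simple zero.

Finally, $\nabla U=s^{\gamma-1}b\,(e_s-ae_r)$ with $b=\gamma g/(1-m)$, and
\begin{equation}\label{b}
\frac{\dot b}b=\frac m{1-m}\Bigl(\frac{\dot a}a+\frac1p\Bigr)=\lambda.
\end{equation}
So $DF(\nabla U)=s^{-\gamma}B\,(e_s-\E(a)e_r)$ with $B=b^{p-1}\varphi(a)^p/(1+mq)$. This field is divergence-free if and only if
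$$(1+q)\frac{\dot B}B+eq\frac{\dot a}a=(k-1)(q_*-q),\qquad\text{where}\quad\frac{\dot B}B=(p-1)\frac{\dot b}b+\frac{mq(p-1-e)}{1+mq}\,\frac{\dot a}a.$$
Inserting the first equality of \eqref{b} and multiplying by $(1-m)(1+mq)$ gives \eqref{ode}. For $p=1$ the same computation applies to $\mathcal N(e_s-ae_r)$.
\end{proof}

We shall use the following remark. A smooth, divergence-free, $(-\gamma)$-homogeneous field on one side of a cone $\{\tau=\text{const}\}$ extends to $\R^{2k}\setminus\{0\}$ with the same properties. Indeed, take any smooth homogeneous extension $\sigma$ and subtract $X\dv\sigma/(2k-1-\gamma)$.

Now fix $\vartheta\in(0,1)$ and put
$$\rho=\frac{r^2-\vartheta^2s^2}{R^2},\qquad A=\{\rho<0\},\quad E=\{\rho>0\},\quad\Gamma=\{\rho=0\},\qquad\nu=\frac{e_r-\vartheta e_s}{\sqrt{1+\vartheta^2}}.$$
In the next statement, $(F,U)$ is the pair of Lemma \ref{cone}, with $p>1$, after the dilation of $y$ which carries $\{\tau<\tau_0\}$ to $A$. We also allow $F$ to be multiplied by a positive constant. The extension of $U$ by zero is denoted by $U^+$.

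\begin{Prop}\label{calib}
Let $j(X,t)$ be a $C^1$ vector field for $X\neq0$, $t\ge0$, such that
$$j(hX,h^\gamma t)=h^{-\gamma}j(X,t)\ \text{ for }h>0,\qquad j(X,U(X))=DF(\nabla U(X))\ \text{ in }A.$$
Let $z(X)$ be a $0$-homogeneous $C^1$ vector field with $z=\nu$ on $\Gamma$ and $z\cdot e_s\le0$. Set
$$Z(X,t)=\int_0^tj(X,t')\,dt',\qquad\Phi=F^*(j)+\dv_XZ,\qquad f(X)=\Phi(X,U^+(X)).$$
Assume that, for $R=1$ and all $t\ge0$,
\begin{gather}
|j|+|\nabla_Xj|\le C,\qquad|j|+\rho^+\ge c,\qquad\Phi\le f-c\,|j-j(X,U^+)|^2,\tag{C1}\\
|z|\le1-c\rho^2,\qquad\rho\,(\dv z-f)\ge c\rho^2.\tag{C2}
\end{gather}
Then, for every $n\ge2k$, an example as in Theorem \ref{T3} exists for these $k$ and $p$. Its integrands are quadratic forms if $F$ is one.
\end{Prop}

\begin{proof}
Pointwise inequalities are written for $R=1$ and extended by homogeneity.

\smallskip\noindent{\bf Step 1.} {\it The second phase.}
Apply Lemma \ref{cone} to the Euclidean norm, exchange $x$ and $y$, and dilate $y$ so that the cone becomes $E$. Multiply the solution by a negative constant and the integrand by a positive one. By symmetry and homogeneity, the constants can be chosen to give an extension of $U$, negative in $E$, and a $p$-th power $F_1$ of a Hilbert norm, such that
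$$U\in C^{1,1}_{\rm loc}(\R^{2k}\setminus\{0\}),\qquad\dv DF_1(\nabla U)=0\ \text{ in }E,\qquad F_1(\nabla U)=F(\nabla U)\ \text{ on }\Gamma.$$
Let $\sigma_1$ be a divergence-free homogeneous extension of $DF_1(\nabla U)|_E$. On $\Gamma$ the gradient of $U$ is normal, so Euler's identity gives
\begin{equation}\label{flux}
\sigma_1\cdot\nu=j(X,0)\cdot\nu\qquad\text{on }\Gamma.
\end{equation}

Add to $f$ a multiple of $\rho^+/R$ so small that (C2) persists. Since $|j(X,U^+)-DF(\nabla U)|\le C\rho^+$, (C1) gives, for some $c_1>0$,
\begin{equation}\label{Z0}
\Phi\le f-c_1|j-DF(\nabla U)|^2,\qquad\dv_XZ\le f-c_1.
\end{equation}
Taking $t=0$ shows that $f\ge c_1$. For $t<0$ define $j(X,t)=(1-\alpha)j(X,0)$, where $\alpha=\min\{1,|t|/(\delta_0R^\gamma)\}$. Then $|\dv_XZ|\le C\delta_0\alpha$ and, by convexity,
$$f-\Phi\ge(1-\alpha)\bigl(f-\Phi(X,0)\bigr)+\alpha(f-C\delta_0).$$
We fix $\delta_0$ small. After reducing $c_1$, \eqref{Z0} holds for all $t\in\R$.

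\smallskip\noindent{\bf Step 2.} {\it The field which calibrates the interface.}
Let $Y=z+C_1X/R$, with $C_1$ so large that $\dv Y\ge1+2|Y|$ for $R=1$. This is possible because $2k-1>2$. Let $0<\delta\ll\eta\ll1$ and $\theta=t/R^\gamma$. Take a smooth logarithmic cut-off $\zeta(\theta)\in[0,1]$ with $\zeta=0$ for $|\theta|\ge\delta$, $\zeta=1$ on some interval $|\theta|\le\delta_1$, and $|\theta\zeta'|\le\delta$. Put
$$\phi=\frac{\eta\,\theta^2}{\theta^2+\delta_1^2},\qquad\z(X,t)=\zeta\,(z-\phi Y+t\sigma_1-Z),\qquad Z_1=Z+\z,\qquad j_1=\partial_tZ_1,$$
and $f_1=\max\{\dv z,\ f-c_1/(2R)\}$. We claim that
\begin{equation}\label{Z1}
|\z|\le1,\qquad|\z-\zeta z|\le C\eta\zeta,\qquad\dv_XZ_1\le f_1-\frac\phi2,\qquad|j_1-\sigma_1|^2\le C_{\eta,\delta}\,\phi,
\end{equation}
where $C$ does not depend on $\eta,\delta$.

For $|t|\le\delta$ we have $|t\sigma_1-Z|\le C|t|$, which gives the second bound. Moreover $|z\cdot(t\sigma_1-Z)|\le C(|\rho t|+t^2)$ by \eqref{flux}, and $z\cdot Y\ge1-C|\rho|$. Hence
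$$|z-\phi Y+t\sigma_1-Z|^2\le1-c\rho^2-2\phi+C\bigl(|\rho|\phi+|\rho t|+\phi^2+t^2\bigr)\le1-2\phi+C(\phi^2+t^2).$$
As $\phi\le\eta$ and $t^2\le2\delta^2\phi/\eta$, the first bound follows.

Next write
$$Z_1=t\sigma_1+\zeta(z-\phi Y)+(1-\zeta)(Z-t\sigma_1).$$
Since $0\le\theta\phi'\le2\phi$, we have $\dv_X(\phi Y)=\phi\dv Y-\gamma\theta\phi'\,Y\cdot X\ge\phi$. So, by \eqref{Z0},
$$\dv_XZ_1\le\zeta(\dv z-\phi)+(1-\zeta)(f-c_1)+C|\theta\zeta'|\le f_1-\phi+C|\theta\zeta'|.$$
Where $|\theta|\ge\delta_1$ we have $\phi\ge\eta/2$, and $j_1$ is bounded. Where $|\theta|\le\delta_1$ we have $\zeta'=0$ and $j_1-\sigma_1=-\phi'Y$. This gives the last two bounds.

\smallskip\noindent{\bf Step 3.} {\it Pointwise inequalities.}
For small $\e>0$ put
$$\kappa=1-\e,\qquad W_0=F,\qquad W_1=\e^{1-p}F_1,\qquad u=\kappa U^++\e U,$$
so that $W_1^*=\e F_1^*$. Write a competitor as $v=\kappa V+\e U$, and evaluate all fields at $t=V(X)$. For $H=F,F_1$, the conjugate $H^*$ is smooth away from $0$, and $\nabla U\neq0$. So, for bounded $\sigma$,
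$$\sigma\cdot\nabla U-H^*(\sigma)\ge H(\nabla U)-C|\sigma-DH(\nabla U)|^2.$$
Together with Fenchel's inequality this gives
\begin{align*}
W_0(\nabla v)&\ge\kappa\bigl(j\cdot\nabla V-F^*(j)\bigr)+\e F(\nabla U)-C\e|j-DF(\nabla U)|^2,\\
W_1(\nabla v)&\ge\kappa\,j_1\cdot\nabla V+\e F_1(\nabla U)-C\e|j_1-DF_1(\nabla U)|^2.
\end{align*}
Use \eqref{Z0}, \eqref{Z1} and $|\sigma_1-DF_1(\nabla U)|\le C\rho^-$. For $\e$ small we obtain
\begin{equation}\label{point}
W_0(\nabla v)\ge\kappa\dv[Z(X,V)]+g_0,\qquad W_1(\nabla v)\ge\kappa\dv[Z_1(X,V)]+g_1,
\end{equation}
where
$$g_0=\e F(\nabla U)-\kappa f,\qquad g_1=\e F_1(\nabla U)-\kappa f_1-C\e(\rho^-)^2/R.$$
For $v=u$, the first inequality in \eqref{point} is an equality in $A$. The second is an equality in $E$, where $V=0$, $Z_1=z$ and $f_1=\dv z$. Finally, $\rho(f_1-f)\ge c\rho^2$ and $|F_1(\nabla U)-F(\nabla U)|\le C|\rho|$. So, for $\e$ small,
\begin{equation}\label{g}
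g_0\le g_1\ \text{ in }A,\qquad g_1\le g_0\ \text{ in }E.
\end{equation}

\smallskip\noindent{\bf Step 4.} {\it The data of {\rm(P)}.}
If $n>2k$, extend all functions and fields independently of the new variables, and replace $H=F,F_1$ by $(H(\xi')^{2/p}+|\xi''|^2)^{p/2}$, where $\xi=(\xi',\xi'')\in\R^{2k}\times\R^{n-2k}$. Step 3 remains valid. These integrands are $C^1$, and their Hessians are comparable to $|\xi|^{p-2}I$. Hence, for $\e$ small, $W_0/\kappa$ and $(W_1-W_0)/\kappa$ satisfy (H1)--(H2) with $\mu=0$. We take them as the two integrands in \eqref{energy}. For $N$ large let
$$\Om=\{r<N,\ s<1+(\vartheta-r)^+\}\times(0,1)^{n-2k},\qquad u_0=u,\qquad d=|E\cap\Om|.$$

Let $(v,E')$ be admissible for (P) and let $A'=\Om\setminus E'$. By truncation we may assume that $v$ is bounded. Then $Z(X,V)$ and $\z(X,V)$ belong to $W^{1,1}(\Om)$, and their traces do not depend on $v$. By \eqref{point} and \eqref{g},
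$$\mathcal I(v,E')\ge I_0+P(A',\Om)-\int_{A'}\dv[\z(X,V)],$$
where $I_0$ does not depend on $(v,E')$, and equality holds for $(u,E\cap\Om)$. It remains to prove that
\begin{equation}\label{last}
P(A',\Om)-\int_{A'}\dv[\z(X,V)]\ge-\int_{\partial\Om\cap A}\z(X,U^+)\cdot\nu_\Om\,d\Ha^{n-1},
\end{equation}
since this too is an equality for $(u,E\cap\Om)$.

Let $D_N=\Om\cap\{r>N/2\}$, $\psi=(2r/N-1)^+$ and $\hat z=\z(X,V)-\psi z$. By \eqref{Z1} and (C2), $|\hat z|\le1$ in $\Om$, and $|\hat z|\le|z|+C\eta\le1-c$ in $D_N$. Also $|\dv(\psi z)|\le C/N$. We check the sign of $\hat z\cdot\nu_\Om$, which vanishes on the faces coming from $(0,1)^{n-2k}$.

On the rest of $\partial\Om\cap E$ we have $\hat z=(1-\psi)z$, and either $r=N$ or $\nu_\Om=e_s$. So $\hat z\cdot\nu_\Om\le0$ there. On the rest of $\partial\Om\cap A$ we have $\nu_\Om=(e_r+e_s)/\sqrt2$, and $\hat z=0$ unless $U\le\delta R^\gamma$. In the latter case $\hat z=\zeta(\nu+O(\eta))$. As $\vartheta<1$, we get $\hat z\cdot\nu_\Om\ge0$ there.

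The Gauss--Green formula for $\hat z$ on $A'$ now shows that the left side of \eqref{last} exceeds the right side by at least
$$c\,P(A',D_N)-\frac CN|A'\cap D_N|.$$
The volume $|A'|=|A\cap\Om|$ does not depend on $N$. For $N$ large, cover $D_N$ with bounded overlap by uniformly Lipschitz subdomains of bounded diameter, each of volume larger than $2|A'|$. The relative isoperimetric inequality in these subdomains gives $|A'\cap D_N|\le CP(A',D_N)$, with $C$ independent of $N$. So \eqref{last} holds for $N$ large.

Thus $(u,E\cap\Om)$ solves (P). Its singular set is $\Om\cap\{X=0\}$, and $u$ is $\gamma$-homogeneous in $X$ and not zero.
\end{proof}

\section{Proof of Theorem \ref{T3} -- Singular minimizers}

We verify the hypotheses of Proposition \ref{calib}. Those on $j$ are preserved by dilations of $y$, with $j$ transformed as a vector field. They are also preserved when $F$ and $j$, and hence $f$, are multiplied by the same positive constant. We begin with the simpler case.

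\begin{proof}[Proof of Theorem \ref{T3}, case {\rm(ii)}]
Let $k=4$ and $\E(a)=a$. Let $j(X,t)=\sigma(X)$ be a divergence-free homogeneous extension of $DF(\nabla U)$, fixed before the dilation. Then $\Phi=f=F^*(\sigma)$ and (C1) holds. Take
$$z=(1-\epsilon\rho^2)\,\frac{r^{5/2}e_r-\vartheta^{7/2}s^{5/2}e_s}{(r^5+\vartheta^7s^5)^{1/2}},$$
which is of class $C^2$. For $\vartheta=1$ and $\epsilon=0$, with $l=\frac14\log\tau$, one computes
$$\dv z=\frac{(rs)^{13/4}}{(r^5+s^5)^{3/2}}\,(6\sinh13l-11\sinh7l).$$
Since $13\sinh7l\le7\sinh13l$ for $l\ge0$ and $77<78$, we get $\rho\dv z\ge c\rho^2$ for $R=1$. This persists for a small $\epsilon>0$, which we fix.

For $\vartheta<1$, on $\Gamma\cap\{R=1\}$ the divergence of $z$ equals the mean curvature $H_\vartheta=3(\vartheta^{-1}-\vartheta)>0$. By continuity in $C^1$, $\rho(\dv z-H_\vartheta)\ge c\rho^2$ for $\vartheta$ near $1$, with $c$ independent of $\vartheta$. Multiply $F$ and $j$ by the constant for which $f=H_\vartheta$ on $\Gamma\cap\{R=1\}$. Then $|f-H_\vartheta|\le CH_\vartheta|\rho|$. As $H_\vartheta\to0$ when $\vartheta\to1$, (C2) holds for $\vartheta$ near $1$.
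\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}, case {\rm(i)}]
Let $k=2$. We calibrate one level set strictly for $p=1$, perturb to $p>1$, and obtain $j$ by scaling.

\smallskip\noindent{\bf Step 1.} {\it The norm.} For small $\epsilon\ge0$ put
$$q_0=\frac{1+\epsilon\tau^2+2\tau^4}{2+\epsilon\tau^2+\tau^4},\qquad a_0=\tau\,\frac{4\epsilon+(18+\epsilon^2)\tau^2+6\epsilon\tau^4+3\tau^6}{3+6\epsilon\tau^2+(18+\epsilon^2)\tau^4+4\epsilon\tau^6},\qquad m_0=\tau a_0.$$
Both $q_0$ and $a_0$ turn into their reciprocals under $\tau\mapsto1/\tau$. Direct computation gives
$$\dot q_0=\frac{2\tau^2(\epsilon+6\tau^2+\epsilon\tau^4)}{(2+\epsilon\tau^2+\tau^4)^2},\qquad m_0=\frac{\dot q_0+2q_0-1}{\dot q_0+2q_0-q_0^2}.$$
The second identity is equivalent to
\begin{equation}\label{p1}
(q_0+\dot q_0)(1-m_0)=(1+m_0q_0)(1-q_0).
\end{equation}
For $\epsilon=0$,
$$\frac{\dot a_0}{a_0}=3-\frac{140\,\tau^4}{(6+\tau^4)(1+6\tau^4)}\ge\frac17,$$
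with equality at $\tau=1$. Near $\tau=0$ we have $\dot a_0/a_0\ge1/2$ uniformly in $\epsilon$, because the numerator in $a_0$ is increasing. So we can fix $\epsilon>0$ such that
$$a_0'>0\ \text{ on }\R,\qquad\alpha:=a_0'(1)\in(0,1/2).$$
Define $\E$ by $\E(a_0(\tau))=\tau q_0(\tau)$. It has the properties required in Section 5. By \eqref{p1}, $a_0$ is the solution of \eqref{ode} for $p=1$.

For $\tau<1$ let
$$w=s^{1+\alpha}\exp\Bigl(-(1+\alpha)\int_0^\tau\frac{a_0}{1-m_0}\Bigr).$$
Since $\dot m_0(1)=1+\alpha$, $w$ continues analytically across $\tau=1$ with a simple zero. By the symmetry of $a_0$, the continuation satisfies $w(y,x)=-w(x,y)$. So $w$ is smooth in $\R^4\setminus\{0\}$, its gradient does not vanish, and $w_r<0<w_s$ where $rs\ne0$. By Lemma \ref{cone} and symmetry, $\n_0:=\mathcal N(\nabla w)$ is divergence-free.

\smallskip\noindent{\bf Step 2.} {\it A strict calibration of $\{w=1\}$.} Put
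$$\hat w=\frac{w-1}{1+R^{1+\alpha}},\qquad T=\frac{rs}{R^{2+\alpha}}\,(w_se_r-w_re_s).$$
The field $T$ is smooth, $0$-homogeneous and orthogonal to $\nabla w$. Since $(w_se_r-w_re_s)/(rs)$ is divergence-free,
$$R\dv(\hat wT)=\hat w\left[\Bigl(2-\alpha-\frac{(1+\alpha)R^{1+\alpha}}{1+R^{1+\alpha}}\Bigr)\frac{T\cdot X}R+2(1+\alpha)\frac{w\,(s^2-r^2)}{R^{3+\alpha}}\right].$$
The coefficient in parentheses is at least $1-2\alpha>0$. The term $T\cdot X$ is positive unless $rs=0$, and $w(s^2-r^2)$ is positive unless $r=s$. So the bracket is bounded below by a positive constant.

As $T\perp\nabla w$, we have $\|\n_0+\epsilon'\hat wT\|_*=1+O((\epsilon'\hat w)^2)$. Hence, for a small fixed $\epsilon'>0$,
\begin{equation}\label{n1}
\n_1:=\frac{\n_0+\epsilon'\hat wT}{\|\n_0+\epsilon'\hat wT\|_*}\qquad\text{satisfies}\qquad R\dv\n_1=\beta_1\hat w,\quad\beta_1\ge c>0.
\end{equation}
Here $\n_1$, $\hat w$ and $\beta_1$ are smooth functions of $X/R$ and of $(1+R^{1+\alpha})^{-1}\in[0,1]$.

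\smallskip\noindent{\bf Step 3.} {\it The solution for $p$ near $1$.}
Let $a,m,q,\tau_0,U$ be given by Lemma \ref{cone}. As $p\to1$, $a\to a_0$ smoothly on $[0,\tau_1]$ for each $\tau_1<1$. So $U^{1/\gamma}\to w^{1/(1+\alpha)}$ smoothly on compact subsets of $\{r<s\}$. In particular, the hypersurface $S:=\{U=1\}\subset\{R\ge1\}$ converges to $\{w=1\}$, smoothly on bounded sets.

Let $\eta>0$ be small. Choose $\tau_1\in(1-\eta,1)$ with $1-m_0(\tau_1)<\eta^2$. Since $m$ is increasing, $1-m<\eta^2$ on $[\tau_1,\tau_0]$ for $p$ near $1$. We claim that also $\tau_0<1+\eta$. If not, on $[1+\eta/2,1+\eta]$ we have $1/2\le a\le1$ and $q\le1/\tau$, so $q_*-q\ge\eta/4$. Then \eqref{lam} gives
$$\dot m\ge c\,\frac{\gamma^2+\eta(1-m)}{\gamma+(1-m)^2},\qquad\text{whence}\qquad c\eta\le\int_0^{\eta^2}\frac{\gamma+l^2}{\gamma^2+\eta l}\,dl\le C\,\frac{\gamma|\log\gamma|}\eta+\eta^3.$$
This is false for $\eta$ small and $p$ near $1$. In particular $\tau_0\to1$.

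We write $o(1)$ for quantities that tend to zero uniformly when first $p\to1$ and then $R_0\to\infty$. On $S\cap\{R\ge R_0\}$ we have shown that $\tau,m,a,q=1+o(1)$. By \eqref{lam},
\begin{equation}\label{small}
\bigl(\gamma+(1-m)^2\bigr)\lambda=o(1),\qquad|\dot a|\le C\bigl(1+(1-m)\lambda\bigr).
\end{equation}
Along $S$ we have $\dot R/R\ge m/(1-m)$, so we can use $R$ as a parameter. Then
\begin{equation}\label{slow}
R\Bigl|\frac{d\tau}{dR}\Bigr|+R\Bigl|\frac{da}{dR}\Bigr|=o(1),\qquad R\|\nabla U\|\le\frac{C\gamma}{1-m}\qquad\text{on }S\cap\{R\ge R_0\}.
\end{equation}

\smallskip\noindent{\bf Step 4.} {\it The field $z$.}
Let $\chi$ be smooth and nondecreasing, with $\chi(l)=l$ near $0$ and $\chi=1$ on $[1/2,\infty)$. In the variables of Proposition \ref{calib} put
$$z=\frac{(1-\epsilon''\rho^2)\,\chi(l)}{\sqrt{1+\vartheta^2}}\Bigl(e_r-\frac{2\vartheta l}{1+l^2}\,e_s\Bigr),\qquad l=\frac r{\vartheta s}.$$
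For $\epsilon''=0$ we have $(r^2+\vartheta^2s^2)^{1/2}\dv z\ge c-C\vartheta^2$. Fix $\vartheta$, and then $\epsilon''>0$, so small that $\dv z>0$. Put
$$f_0:=(1-\rho/2)\dv z.$$
Then (C2) holds as soon as
\begin{equation}\label{goal}
f\ge f_0\ \text{ in }A,\qquad f=f_0\ \text{ in }E.
\end{equation}
We now return to the variables of Step 3, composing $f_0$ with $(x,y)\mapsto(x,\tau_0y/\vartheta)$. Then $f_0$ is $(-1)$-homogeneous, and $\log f_0$ and its derivatives are bounded on the unit sphere uniformly as $p\to1$.

\smallskip\noindent{\bf Step 5.} {\it A strict calibration of $S$.} On $S$ define
$$\mathbf v=\mathcal N(\nabla U)-\n_1,\qquad\psi=\log\bigl(\|\nabla U\|^p/f_0\bigr).$$
On bounded parts of $S$, $\mathbf v\to0$ and $\psi-p\log\gamma$ stays bounded, with all derivatives. For $R\ge R_0$ write $\mathbf v=v_1(R)e_r+v_2(R)e_s$ and $\psi=\psi(R)$. By Step 3, $|v_i|+R|v_i'|=o(1)$. Moreover $\psi=p\log(b\varphi(a))-\log(sf_0)$, so \eqref{b} gives $R|\psi'|\le C(1-m)(1+\lambda)$. By \eqref{small} and \eqref{slow},
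\begin{equation}\label{psi}
\bigl(\gamma+R\|\nabla U\|\bigr)R|\psi'|\le C\gamma(1+\lambda)=o(1).
\end{equation}

We extend $\mathbf v$ and $\psi$ to $\R^4$. For $R\ge R_0$ use $\psi(R)$ and $\chi_1(\tau)(v_1e_r+v_2e_s)$, where $\chi_1\in C_c^\infty(0,\infty)$ equals $1$ on $[1/2,2]$. For $R\le2R_0$ use a tubular neighbourhood of $S$, so that $\mathbf v$ and $\psi-p\log\gamma$ keep the above bounds and vanish near the origin. Join the two extensions by a radial cut-off. Put
$$h=\exp(\psi)f_0,\qquad\n=\frac{\n_1+\mathbf v}{\|\n_1+\mathbf v\|_*},\qquad J=h^\gamma\n.$$
Then $F^*(J)=\gamma h$, and $J=\sigma:=DF(\nabla U)$ on $S$. Consider
\begin{equation}\label{G}
\mathcal G:=Rh^{-\gamma}\bigl(\dv J-\partial_R(Rh)\bigr)=R\dv\n+\gamma R\,\n\cdot\nabla\log h-R^2h^{1/p}\partial_R\psi.
\end{equation}

First, $\mathcal G=0$ on $S$. Indeed, there $\nabla(J-\sigma)=\xi\otimes\nabla U$ for some vector $\xi$, so $\dv J=\xi\cdot\nabla U$. Since $RF^*(\sigma)$ is $0$-homogeneous and $DF^*(\sigma)=\nabla U$, also
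$$\gamma\,\partial_R(Rh)=(\xi\cdot\nabla U)(X\cdot\nabla U)=\gamma\,\xi\cdot\nabla U.$$

Second, $\mathcal G$ is close to $\beta_1\hat w$. For $R\le2R_0$ we have $Rh\le C(R_0)\gamma^p$. So $\mathcal G-\beta_1\hat w\to0$ uniformly there as $p\to1$, and in $C^1$ on $\{1/2\le R\le2R_0\}$. For $R\ge2R_0$, $h^{1/p}$ is comparable to the value of $\|\nabla U\|$ on $S$ at the same radius. By \eqref{psi} and the bounds on $v_i$, $\mathcal G-\beta_1\hat w=o(1)$ there. The same holds for its $\tau$-derivative at fixed $R$ when $1/2\le\tau\le2$, because $v_1,v_2,\psi$ depend only on $R$.

Now, there are $c_0,R_1>0$, independent of $p$ and $R_0$, such that in $\{|\hat w|\le c_0\}$ the derivative of $\beta_1\hat w$ is bounded below by a positive constant in the direction $\nabla w$ for $R\le2R_1$, and in the direction $-\partial_\tau$ for $R\ge R_1$. Outside this set $|\beta_1\hat w|\ge c$, while $\hat w=o(1)$ on $S$. So we can fix $R_0$, and then $p_0>1$, such that for $1<p<p_0$
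\begin{equation}\label{sign}
\mathcal G\text{ has the sign of }U^+-1,\qquad|\mathcal G|\ge c\min\{1,\dist(X,S)/R\}.
\end{equation}

\smallskip\noindent{\bf Step 6.} {\it Conclusion.}
Fix $p\in(1,p_0)$; constants may now depend on $p$. For $t>0$ let
$$X'=t^{-1/\gamma}X,\qquad j(X,t)=t^{-1}J(X')=\bigl(\exp(\psi(X'))f_0(X)\bigr)^\gamma\,\n(X').$$
This field has the required homogeneity, and $j(X,U(X))=\sigma(X)$ where $U>0$.

Let $R=1$. For small $t$, $j$ is a smooth function of $X$, of $t^{(1+\alpha)/\gamma}$, and of the value of $\tau$ on $S$ at radius $t^{-1/\gamma}$. That value solves $(1+\tau^2)^{-\gamma/2}g(\tau)=t$, and it is smooth up to $t=0$ because $g$ has a simple zero. So $j$ is $C^1$ up to $t=0$. For large $t$, $\psi(X')$ is constant and $\n=\n_1$. Hence $c\le|j|\le C$ and $|\nabla_Xj|\le C$.

From $F^*(j)=\gamma|X'|h(X')$ and \eqref{G} we get
$$\partial_t\Phi(X,t)=\|j\|_*\,\mathcal G(X').$$
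The function $(1-U^+)/R^\gamma$ takes the value $t-U^+(X)$ at $X'$. It vanishes on $S$, and its gradient is at most $C/R$ for $R\ge1/3$. So \eqref{sign} shows that $\partial_t\Phi$ has the sign of $U^+(X)-t$, and that $|\partial_t\Phi|\ge c\min\{1,|t-U^+(X)|\}$. Integrating,
$$f(X)-\Phi(X,t)\ge c\min\{1,|t-U^+(X)|^2\}\ge c\,|j(X,t)-j(X,U^+(X))|^2.$$
This completes (C1).

Finally, $f\ge\Phi(\cdot,0)=\gamma\exp(\psi(\infty))f_0$, with equality where $U^+=0$. After multiplying $F$ and $j$ by a constant and dilating $y$, this is \eqref{goal}. Proposition \ref{calib} applies.
\end{proof}

\end{document}
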